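# The generalized parabolic Anderson model on $\mathbb R^d$ in the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and uniqueness for $(\partial_t-\Delta)u=\sum_iF_i(u)\xi_i$ on $\mathbb R^d$, with bounded nonlinearities and noises of regularity $-1-\kappa$, for every $0<\kappa<1$. On the whole space the best previous range was $\kappa<\sqrt5-2$, with sufficiently small polynomial weights. We replace smallness of the weights by explicit growth conditions. For $\kappa<1/3$, counterexamples show that our thresholds on the growth of the initial datum, one for existence and one for uniqueness, are sharp.

## 1. Introduction

Let $L=\partial_t-\Delta$ and let $T>0$ be arbitrary. We study
$$Lu=\sum_{i=1}^mF_i(u)\xi_i\quad\text{on }\Omega=(0,T)\times\mathbb R^d,\qquad u(0)=u_0,\tag{1}$$
where the $\xi_i$ have parabolic regularity $-1-\kappa$. The equation is singular for $\kappa>0$ and subcritical for $\kappa<1$.

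### Previous results

On the torus, global bounds for small $\kappa$ are due to Chandra, de Lima Feltes and Weber [CFW] and to Shen, Zhu and Zhu [SZZ1]. Bringmann and Cao [BC] treated the sine-Gordon model for $\beta^2<6\pi$. Esquivel and Schwarzfischer [ES] then reached every $\kappa<1$ on the torus, and Sauer and Steele [SS] extended their method to the periodic generalized KPZ equation.

On the whole space, the linear equation was solved by Hairer and Labbé [HL]. For nonlinear $F$, the best result we know is that of Shen, Zhu and Zhu [SZZ2, Theorem 2.2]. It assumes $d=2$, $m=1$, $\kappa<\sqrt5-2$, a noise in $L^\infty_TC^{-1-\kappa}$ and $u_0\in C^{1-\kappa}$, both with sufficiently small polynomial weights. It gives existence for $F\in C_b^2$, and uniqueness when $F''$ is Lipschitz.

The argument of [ES] compares $u$ with solutions started from the constants $\pm\|u(t)\|_\infty$, over a time step determined by the global norm of the noise. On $\mathbb R^d$ both norms are typically infinite, and uniqueness does not follow from the local theory.

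### New results

Put $\alpha=1-\kappa$, $N=\lfloor2/\alpha\rfloor$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $P_t=e^{t\Delta}$. The noise is given as a model in the sense of [H]. Models, their size, and solutions are defined in Section 2. For some $s\ge0$ and $K_0\ge1$ we assume:

**(H)** The model has size at most $K_0\langle x\rangle^s$ on every parabolic ball $B_r(t,x)\subset\Omega$ with $r\le1$.

Thus a term containing $n$ noises may grow like $\langle x\rangle^{ns}$.

**Theorem 1.** Let $0<\kappa<1$, $d,m\ge1$ and $F_i\in C_b^N(\mathbb R)$, and assume (H). Let $u_0$ be measurable with $|u_0|\le M_0\langle x\rangle^D$, where
$$\frac{2s}{1-\kappa}\le D<D_*:=\frac{1+\kappa-s}{\kappa}.\tag{E}$$

1. Equation (1) has a solution with $|u|\le C\langle x\rangle^D$ on $\Omega$. Every solution with $\sup_t|u(t,x)|=o(|x|^{D_*})$ obeys this bound. The constant depends on the model and on $u_0$ only through $K_0$ and $M_0$.
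2. The solution is unique in this class if the $F_i^{(N)}$ are Lipschitz and
$$2s+(1+\kappa)D\le2(1-\kappa).\tag{U}$$
3. Under the assumptions of part 2, let models $(\Pi^n,\Gamma^n)$ and data $u_{0,n}$ satisfy the hypotheses with the same constants. Suppose $u_{0,n}\to u_0$ in $L^1_{\rm loc}$, $\Gamma^n_{yz}\to\Gamma_{yz}$, and $\Pi^n_z\tau\to\Pi_z\tau$ as distributions, for all $y,z,\tau$. Then $u_n\to u$ locally uniformly in $\Omega$.

For bounded $u_0$ this gives existence for all $s<1-\kappa$ and uniqueness for $s\le(1-\kappa)^2/2$.

For $\kappa<1/3$ we have $N=2$, so the assumptions on $F$ are those of [SZZ2]. In the language of that paper, with $\rho_s=\langle x\rangle^{-s}$, we obtain the following.

**Corollary 2.** Let $\kappa<1/3$, $m=1$ and $F\in C_b^2$. Let $(\eta,\Psi)\in L_T^\infty C^{-1-\kappa}(\rho_s)\times L_T^\infty C^{-2\kappa}(\rho_{2s})$, and let $u_0,s,D$ be as in Theorem 1. Then there is a paracontrolled solution with $|u|\lesssim\langle x\rangle^D$. If $F''$ is Lipschitz and (U) holds, it is the only paracontrolled solution that is $o(|x|^{D_*})$.

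Here paracontrolled solutions use the ansatz and product of [SZZ2], without prescribing the particular weights in space and time; see Section 6.

**Theorem 3.** Let $0<\kappa<1/3$, $0\le s<1-\kappa$, $m=2$ and $F=(\cos,\sin)$.

1. If (U) fails, there are a model satisfying (H) and a smooth $u_0=O(\langle x\rangle^D)$ for which (1) has two different solutions, both $O(\langle x\rangle^D)$.
2. If $D>D_*$, there is a model satisfying (H) for which (1) with $u_0=\langle x_1\rangle^D$ has no polynomially bounded solution on $\Omega$.

We do not decide the cases $D=D_*$ or $s\ge1-\kappa$, nor sharpness for $\kappa\ge1/3$ or for $m=1$.

**Random noise.** All our results are deterministic. If the norms of a random admissible model on unit balls have uniformly bounded moments of every order, Borel–Cantelli gives (H) almost surely for every $s>0$. Theorem 1 then gives well-posedness for $0<D<2(1-\kappa)/(1+\kappa)$. Local moment bounds of this kind are the subject of [CH], which includes spatial white noise in dimension three, and of [CHS] for the sine-Gordon model with $\beta^2<8\pi$. We do not reprove them.

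### Method

There are three main steps.

* A comparison principle holds directly for modelled distributions, for any model and without smooth approximation (Proposition 8).
* At a point of contact with a smooth barrier, $u$ behaves like a subsolution of $Lu\lesssim K|\nabla u|^{1+\kappa}+K^{2/\alpha}$, where $K$ is the local size of the model (Propositions 9 and 10).
* A solution of oscillation $M$ is regular at scale $(KM)^{-1/\alpha}$ (Proposition 11).

From [ES] we take the idea of comparing with local solutions whose estimates are invariant under $F\mapsto F(\cdot+c)$. Time-dependent exponential weights are used as in [HL, SZZ2]. The contact arguments follow the pattern of viscosity theory. Lemmas 4 and 6 are local versions of results in [H]; see also [MW].

## 2. Setting

For $z=(t,x)$ put $|z|=\max(|t|^{1/2},|x|)$ and $\bar z=x$. Let $B_r(z)$ be the open ball for this distance, and $B_r=B_r(0)$. Define
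$$S_{z,r}(t',x')=z+(r^2t',rx'),\qquad Q_r(z)=S_{z,r}\big([-1,0]\times\{|x'|\le1\}\big).$$
The letter $\phi$ denotes any function in $C_c^\infty(B_1)$ with $\|\phi\|_{C^2}\le1$, and $\phi_z^\lambda=\lambda^{-d-2}\phi\circ S_{z,\lambda}^{-1}$. For smooth $\chi$ put $|\chi|_{B_r(z)}=\|\chi\circ S_{z,r}\|_{C^2(B_1)}$.

**Symbols.** Start from $\mathbf 1,X_1,\dots,X_d$ and close under commutative products and the maps $\sigma\mapsto\mathcal I(\sigma\Xi_i)$. A symbol with $n(\sigma)$ letters $\Xi$ and $k$ letters $X$ has degree $|\sigma|=\alpha n(\sigma)+k$. Put $|\sigma\Xi_i|=|\sigma|+\alpha-2$ and $n(\sigma\Xi_i)=n(\sigma)+1$.

Fix $2-\alpha<\gamma<\gamma'<2$ so that $(2-\alpha,\gamma']$ contains no number $\alpha n+k$ with integers $n,k\ge0$. Then $N\alpha>\gamma'$. Let $V$ be the span of the symbols $\sigma$ of degree less than $\gamma$, and set all higher symbols to zero. So $V$ is a finite-dimensional algebra, and $\mathcal I$ maps $W=\bigoplus_iV\Xi_i$ linearly to $V$.

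We write $a_\sigma$ for the coefficients of $a$, and $f\Xi=\sum_if_i\Xi_i$ for $f\in V^m$. Elements of $\operatorname{span}(\mathbf 1,X_1,\dots,X_d)$ are called *affine*.

**Models.** A model on a convex open set $O$ consists of linear maps $\Gamma_{yz}:V\to V$ and $\Pi_z:W\to\mathcal D'(O)$. For $a\in V$ put $\Gamma_{yz}(a\Xi_i)=(\Gamma_{yz}a)\Xi_i$ and $(\Pi_za)(y)=(\Gamma_{yz}a)_{\mathbf 1}$. We require:

* $\Gamma_{zz}=\mathrm{id}$, $\Gamma_{y'y}\Gamma_{yz}=\Gamma_{y'z}$ and $\Pi_y\Gamma_{yz}=\Pi_z$;
* $\Gamma_{yz}\sigma-\sigma$ has only terms of degree less than $|\sigma|$, and $\Gamma_{yz}X=X+(\bar y-\bar z)\mathbf 1$;
* $\Gamma_{yz}(\sigma\sigma')=\Gamma_{yz}\sigma\,\Gamma_{yz}\sigma'$ if $|\sigma|+|\sigma'|<\gamma$;
* $\Gamma_{yz}\mathcal I\tau-\mathcal I\Gamma_{yz}\tau$ is affine if $|\tau|+2<\gamma$.

The model has *size at most* $K\ge1$ on a ball $B$ if, for all symbols $\sigma,\sigma'\in V$, $\tau\in W$, all $y,z\in B$ and all $B_\lambda(z)\subset B$,
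$$\begin{gathered}|(\Gamma_{yz}\sigma)_{\sigma'}|\le K^{n(\sigma)-n(\sigma')}|y-z|^{|\sigma|-|\sigma'|},\qquad|\Pi_z\tau(\phi_z^\lambda)|\le K^{n(\tau)}\lambda^{|\tau|},\\ \|L\Pi_z\mathcal I\tau-\Pi_z\tau\|_{L^\infty(B)}\le K^{n(\tau)}\quad\text{if }|\tau|+2<\gamma.\end{gathered}\tag{2}$$
Models are assumed to have locally finite size.

Every admissible model in the sense of [H] qualifies, with size at most a constant times one plus its usual local norm. Indeed, by induction, $\Gamma_{yz}\sigma$ is $\sigma$ with $X$ shifted, plus terms with fewer noises. Also $L\Pi_z\mathcal I\tau-\Pi_z\tau$ is the convolution of $\Pi_z\tau$ with a fixed test function, which comes from truncating the heat kernel.

**Modelled distributions.** Put $\|a\|_h=\sum_\sigma|a_\sigma|h^{|\sigma|}$. For a ball $B$ of radius $r$ and $U:B\to V$ with $u=U_{\mathbf 1}$, define
$$[U]_B=\sup_B\|U-u\mathbf 1\|_r+r^\gamma\sup_{y\ne z\in B}\frac{\|U(y)-\Gamma_{yz}U(z)\|_{|y-z|}}{|y-z|^\gamma},\qquad\|U\|_B=\sup_B|u|+[U]_B.$$
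For open $O'\Subset O$, the same formula with $r=1$ defines the Banach space $\mathcal D^\gamma(O')$, and hence $\mathcal D^\gamma_{\rm loc}(O)$. For a model of size at most 1,
$$[U]_{B'}\le(r'/r)^\alpha[U]_B\ \text{ if }B'\subset B\text{ has radius }r',\qquad\|U\|_{B_r(z)}\lesssim\sup_{y\in B_r(z)}\|U\|_{B_{r/8}(y)}.\tag{3}$$
For the second bound, pairs at distance at least $r/8$ are handled by the suprema.

A smooth function $\chi$ is identified with $\chi\mathbf 1+\nabla\chi\cdot X$, so that $\|\chi\|_B\lesssim|\chi|_B$. We set $F(U)=\sum_{k<N}F^{(k)}(u)(U-u\mathbf 1)^k/k!$.

**Reconstruction** [H, Theorem 3.10 and Lemma 6.7]. For $f\in\mathcal D^\gamma_{\rm loc}(O)^m$ there is a distribution $\mathcal R(f\Xi)$ with the following property. If the model has size at most 1 on a ball $B$ of radius $r\le1$, and $B_{2\lambda}(z)\subset B$, then
$$\big|\big(\mathcal R(f\Xi)-\Pi_z(f(z)\Xi)\big)(\phi_z^\lambda)\big|\lesssim r^{-\gamma}\|f\|_B\,\lambda^{\gamma+\alpha-2}.\tag{4}$$
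It is the only distribution for which the left side tends to zero as $\lambda\to0$, locally uniformly in $z$. The last condition in (2) is not needed here. From (2) and (4),
$$|\mathcal R(f\Xi)(\phi_z^\lambda)|\lesssim\|f\|_B\,\lambda^{\alpha-2}.\tag{5}$$
This is the only result about regularity structures that we use without proof.

**Solutions.** For smooth $\chi,g$, we say that $U\in\mathcal D^\gamma_{\rm loc}$ solves $\mathrm{Eq}(\chi,g)$ if
$$U-\mathcal I(\chi F(U)\Xi)\ \text{ is affine},\qquad Lu=\mathcal R(\chi F(U)\Xi)+g.\tag{6}$$
This is the local form of the fixed point problem of [H]. A *solution of* (1) solves $\mathrm{Eq}(1,0)$ on $\Omega$ and has *initial datum* $u_0$, meaning that $u(t)-P_tu_0\to0$ locally uniformly as $t\downarrow0$.

**Scaling.** Suppose the size is at most $K$ on $B_r(z)$, with $r\le1$. Put $S=S_{z,r}$, and $\Sigma\sigma=K^{n(\sigma)}r^{|\sigma|}\sigma$ on $V$ and $W$. The maps $\Sigma\Gamma_{Sy,Sy'}\Sigma^{-1}$ and $\tau\mapsto(\Pi_{Sy}\Sigma^{-1}\tau)\circ S$ form a model of size at most 1 on $B_1$. If $U$ solves $\mathrm{Eq}(\chi,g)$, then for this model
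$$U^{z,r,K}:=\Sigma U\circ S\quad\text{solves}\quad\mathrm{Eq}\big(Kr^\alpha\chi\circ S,\ r^2g\circ S\big).\tag{7}$$
Moreover $[U^{z,r,1}]_{B_1}=[U]_{B_r(z)}$.

Constants in local statements depend only on $\kappa,\gamma,\gamma',d,m$ and the assumed bounds on $F$. In statements on $\Omega$ they may also depend on $T,s,D,K_0,M_0$.

## 3. Local tools

In Lemmas 4–6, $B=B_r(z_0)$ with $r\le1$, and the model has size at most 1 on $B$. By scaling we take $B=B_1$ in the proofs.

**Lemma 4.** We have $\|U\tilde U\|_B\lesssim\|U\|_B\|\tilde U\|_B$. If $[U]_B,[\tilde U]_B\le A$, then $\|F(U)\|_B\le C(A)$. If also $F^{(N)}$ is Lipschitz, then $\|F(U)-F(\tilde U)\|_B\le C(A)\|U-\tilde U\|_B$.

*Proof.* Let $h=|y-z|$ and $\Gamma=\Gamma_{yz}$. Checking on symbols gives
$$\|ab\|_h\le\|a\|_h\|b\|_h,\qquad\|\Gamma a\|_h\lesssim\|a\|_h,\qquad\|\Gamma(ab)-\Gamma a\,\Gamma b\|_h\lesssim h^\gamma\|a\|_1\|b\|_1.$$
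The product estimate follows.

For the second claim, translate $F$ so that $u(z)=0$. Let $P$ be its Taylor polynomial of degree $N-1$ at 0. In the norm $\|\cdot\|_h$,
$$\Gamma F(U(z))=\Gamma P(U(z))=P(U(y))+O(h^\gamma).$$
Since $|u(y)|\lesssim h^\alpha$, we have $|(F-P)^{(k)}(u(y))|\lesssim h^{\alpha(N-k)}$. Hence $\|F(U(y))-P(U(y))\|_h\lesssim h^{N\alpha}\lesssim h^\gamma$.

This argument also applies to $C_b^{N-1}$ functions of two variables whose top derivatives are Lipschitz. Apply it to $\tilde F(a,b)=\int_0^1F'(b+\theta(a-b))\,d\theta$ and use $F(U)-F(\tilde U)=\tilde F(U,\tilde U)(U-\tilde U)$. ∎

Let $G$ be the heat kernel. Fix $\omega\in C_c^\infty(B_1)$ equal to 1 near 0, and put $G_\lambda=G\cdot(\omega\circ S_{0,\lambda}^{-1})$. Then $LG_\lambda=\delta_0-\psi_0^\lambda$ and $G_\lambda-G_{\lambda/2}=\lambda^2\zeta_0^\lambda$ for fixed $\psi,\zeta\in C_c^\infty(B_1)$. Thus, with $\lambda_k=2^{-k}\lambda$,
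$$v=\psi_0^\lambda*v+\sum_{k\ge0}v_k,\qquad v_k=\lambda_k^2\,\zeta_0^{\lambda_k}*Lv.\tag{8}$$
We also use the paraboloid $\mathsf p(t,x)=|x|^2-t$. It satisfies $L\mathsf p=-(2d+1)$, and $\mathsf p\ge\lambda^2$ on the parabolic boundary of $Q_\lambda(0)$.

**Lemma 5 (approximate maximum principle).** Let $v$ be continuous, $g$ smooth, and $Lv=\mathcal R(f\Xi)-g$ in $B$. If $v\le v(z_0)$ on $Q_{r/4}(z_0)$, then $\inf_Bg\le Cr^{\alpha-2}\|f\|_B$.

*Proof.* On $B_{1/2}$ put $\tilde v=v-G_{1/4}*\mathcal R(f\Xi)$. By (5) and the dyadic expansion of $G_{1/4}$, we have $|\tilde v-v|\lesssim\|f\|_B$. Also
$$L\tilde v=\psi_0^{1/4}*\mathcal R(f\Xi)-g\le-b,\qquad b:=\inf_Bg-C\|f\|_B.$$
Since $L\tilde v$ is smooth, so is $\tilde v$. If $b>0$, apply the classical maximum principle to $\tilde v-b\,\mathsf p/(2d+1)$ on $Q_{1/4}(0)$. It gives $b\lesssim\sup_{Q_{1/4}(0)}\tilde v-\tilde v(0)\lesssim\|f\|_B$. ∎

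**Lemma 6 (Schauder estimate).** Let $u$ be bounded and continuous, with $Lu=\mathcal R(f\Xi)$ in $B$. There is exactly one function $u'$ such that the *lift* $U=u\mathbf 1+u'\cdot X+\mathcal I(f\Xi)$ lies in $\mathcal D^\gamma_{\rm loc}(B)$. It satisfies
$$[U]_{B_{r/2}(z_0)}\lesssim\operatorname{osc}_Bu+r^\alpha\|f\|_B,$$
even with $\gamma'$ in place of $\gamma$ on the left.

*Proof.* Two choices of $u'$ differ by a function $p$ with $p(z)\cdot(\bar y-\bar z)=O(|y-z|^\gamma)$, so $p=0$. It therefore suffices to construct and bound $U$ on $B_{1/2}$, since the result can then be applied on small balls. We may assume $\sup|u|+\|f\|_B\le1$.

Fix $z\in B_{1/2}$. Write $f(z)\Xi=a^<+a^>$, where $a^<$ collects the symbols with $|\tau|+2<\gamma$. Those in $a^>$ have $|\tau|+2>\gamma'$. Put
$$b=f(y)\Xi-\Gamma_{yz}a^<=(f(y)-\Gamma_{yz}f(z))\Xi+\Gamma_{yz}a^>.$$
Since $\gamma+\alpha>\gamma'$,
$$|b_\tau|\lesssim\ell^{\gamma'-2-|\tau|}\qquad\text{whenever }|y-z|\le\ell\le1.\tag{9}$$

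Let $v=u-\Pi_z\mathcal Ia^<$. Up to a bounded function, $Lv$ equals $\mathcal R(f\Xi)-\Pi_y(f(y)\Xi)+\Pi_yb$. By (4), (9) and $|\tau|\ge\alpha-2$,
$$|Lv(\phi_y^\mu)|\lesssim\mu^{\alpha-2}(\mu+|y-z|)^{\gamma'-\alpha}\qquad\text{for }\mu,|y-z|\le1/8.$$
Use (8) with $\lambda=1/8$. For a derivative $\partial^j$ of parabolic order $|j|\le2$,
$$|\partial^jv_k(y)|\lesssim\lambda_k^{\alpha-|j|}(\lambda_k+|y-z|)^{\gamma'-\alpha}.\tag{10}$$
Define $u'(z)=\nabla(\psi_0^\lambda*v)(z)+\sum_k\nabla v_k(z)$. This is bounded because $\gamma'>1$.

Let $h=|y-z|\le1/8$. The remainder $v_k(y)-v_k(z)-\nabla v_k(z)\cdot(\bar y-\bar z)$ is $O(\lambda_k^\alpha h^{\gamma'-\alpha}+h\lambda_k^{\gamma'-1})$ if $\lambda_k\le h$. It is $O(h^2\lambda_k^{\gamma'-2})$ otherwise. Summing gives
$$|u(y)-(\Pi_zU(z))(y)|\lesssim|y-z|^{\gamma'}.\tag{11}$$

Now let $y,z\in B_{1/2}$ with $h=|y-z|<1/16$. Then $U(y)-\Gamma_{yz}U(z)=\mathcal Ib+c_0\mathbf 1+c\cdot X$, and $\|\mathcal Ib\|_h\lesssim h^{\gamma'}$ by (9). Apply $\Pi_y$ and use (11) at both base points. The affine function $\Pi_y(c_0\mathbf 1+c\cdot X)$ is then $O(h^{\gamma'})$ on $B_h(y)$, so $|c_0|+h|c|\lesssim h^{\gamma'}$. For $h\ge1/16$, boundedness of $U$ suffices. ∎

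In particular, the notion of solution does not depend on the choice of $\gamma$.

If $f\in\mathcal D^\gamma_{\rm loc}(O)^m$ has compact support, then $G*\mathcal R(f\Xi)$ is bounded and continuous. This follows from (5), since $G-G_\lambda$ is smooth with bounded derivatives. Let $\mathcal Gf$ be its lift. If the size is at most 1 on $O=B_1$ and $\operatorname{supp}f\subset B_{1/2}$, then $\|\mathcal Gf\|_{B_{1/2}}\lesssim\|f\|_{B_1}$.

**Lemma 7.** Let $O'\Subset O$, $\chi\in C_c^\infty(O')$ and $\Phi\in C^\infty(O)$. The map $H\mapsto\mathcal G(\chi F(\Phi+H))$ is continuous and compact on $\mathcal D^\gamma(O')$.

*Proof.* Let $2-\alpha<\gamma_1<\gamma_2\le\gamma'$. A bounded sequence in $\mathcal D^{\gamma_2}(O')$ is equicontinuous. If it converges uniformly, it converges in $\mathcal D^{\gamma_1}(O')$ by interpolation.

By Lemmas 4 and 6 and a finite covering, our map sends bounded sets to bounded sets of $\mathcal D^{\gamma'}(O')$. So it is compact. If $H_n\to H$, then $\chi F(\Phi+H_n)$ is bounded in $\mathcal D^\gamma$ and converges uniformly, hence in $\mathcal D^{\gamma_1}$ for $\gamma_1<\gamma$. Lemma 6 with $\gamma_1$ in place of $\gamma$, and linearity of $\mathcal G$, give continuity. ∎

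## 4. Comparison and growth

**Proposition 8.** Let $U$ and $\tilde U$ solve $\mathrm{Eq}(\chi,g)$ and $\mathrm{Eq}(\chi,\tilde g)$ near $z$. If $u\le\tilde u$ on some $Q_\lambda(z)$ and $u(z)=\tilde u(z)$, then $\tilde g(z)\le g(z)$.

*Proof.* By scaling, assume the size is at most 1 near $z$. We have
$$U(z)=u(z)\mathbf 1+u'(z)\cdot X+\mathcal I\big((\chi F(U))(z)\Xi\big).$$
This expresses each coefficient of $U(z)$ with $n\ge1$ noises through coefficients with fewer noises. By induction, $U(z)$ is determined by $u(z)$ and $u'(z)$. The same induction shows that the coefficients of symbols containing no $X$ are determined by $u(z)$ alone.

Hence $U(z)-\tilde U(z)$ equals $p\cdot X$ plus terms of degree at least $1+\alpha$, where $p=u'(z)-\tilde u'(z)$. Therefore
$$(u-\tilde u)(y)=p\cdot(\bar y-\bar z)+o(|y-z|).$$
As $u-\tilde u$ has a local maximum in space at $z$, we get $p=0$, and so $U(z)=\tilde U(z)$.

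Thus $f=\chi(F(U)-F(\tilde U))\in\mathcal D^\gamma_{\rm loc}$ vanishes at $z$, which implies $\|f\|_{B_r(z)}=O(r^\gamma)$. Lemma 5 for $u-\tilde u$ gives $\inf_{B_r(z)}(\tilde g-g)\le O(r^{\gamma+\alpha-2})$. Let $r\to0$. ∎

**Proposition 9.** There is $\varepsilon_0>0$ with the following property. Let the size be at most $K$ on $B=B_r(z)$, $r\le1$, and let $U$ solve $\mathrm{Eq}(\chi,0)$ on $B$. Let $\Phi$ be smooth, with $u\le\Phi$ on $Q_{r/8}(z)$ and $u(z)=\Phi(z)$. If $0<\varepsilon\le\varepsilon_0$,
$$|\Phi-\Phi(z)|_B\le1\qquad\text{and}\qquad Kr^\alpha|\chi|_B\le\varepsilon,$$
then $\inf_BL\Phi\le C\varepsilon r^{-2}$. The constants do not depend on $U$.

*Proof.* By (7), assume $B=B_1$ and $K=1$. Fix $\omega_1\in C_c^\infty(B_{1/2})$ equal to 1 on $B_{1/4}$. By Lemma 4 there is $C_0$ such that
$$\|\mathcal G(\omega_1\chi F(\tilde\Phi+H))\|_{B_{1/2}}\le C_0\varepsilon\qquad\text{if }\|H\|_{B_{1/2}}\le1,\quad|\tilde\Phi-\tilde\Phi(0)|_{B_1}\le2.$$

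Take $\tilde\Phi=\Phi+2C_0\varepsilon(128\,\mathsf p-1)$. For small $\varepsilon_0$, Lemma 7 and Schauder's fixed point theorem give a fixed point $H$ with $\|H\|_{B_{1/2}}\le C_0\varepsilon$. Then $\tilde U=\tilde\Phi+H$ solves $\mathrm{Eq}(\chi,L\tilde\Phi)$ on $B_{1/4}$.

We have $\tilde u>u$ on the parabolic boundary of $Q_{1/8}(0)$, while $\tilde u(0)<u(0)$. At a first point of contact $z_1$, Proposition 8 gives $L\tilde\Phi(z_1)\le0$. That is, $L\Phi(z_1)\le256(2d+1)C_0\varepsilon$. ∎

For the rest of Sections 4 and 5, assume the hypotheses of Theorem 1. Put
$$\varrho(t)=\frac14\Big(1+\frac1t+\frac1{T-t}\Big)^{-1/2},\qquad\vartheta(t)=\int_0^t\varrho^{\alpha-2}\lesssim t^{\alpha/2}.$$
The ball $B_{\varrho(t)}(t,x)$ lies in $\Omega$. On it, $\varrho$ and $\langle\cdot\rangle$ are comparable to their values at the centre.

Fix a smooth $\iota$ with $\iota=0$ on $(-\infty,1]$ and $\iota=1$ on $[2,\infty)$, and put
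$$\chi_n(t,x)=\iota(nt)\,\iota(n(T-t))\,\big(1-\iota(|x|/n)\big).$$
A *cutoff* is either the constant 1 or a function $\lambda\chi_n$ with $0\le\lambda\le1$. All cutoffs satisfy $|\chi|_{B_{\varrho(t)}(t,x)}\lesssim1$ uniformly.

**Proposition 10.** Let $\chi$ be a cutoff. Let $U$ solve $\mathrm{Eq}(\chi,0)$ on $\Omega$ with initial datum $u_0$ and $\sup_t|u|=o(|x|^{D_*})$. Then $|u|\le C\langle x\rangle^D$.

*Proof.* For $A,R\ge1$ and $\delta>0$, put $\langle x\rangle_R=(R^2+|x|^2)^{1/2}$ and
$$\Phi=(1+\vartheta(t))\Lambda(x),\qquad\Lambda=A\big(\langle x\rangle_R^D+\delta\langle x\rangle_R^{D_*}\big).$$
Implicit constants below do not depend on $A,R,\delta$. Take $A$ large. Then $u<\Phi$ for large $|x|$, and also for small $t$, since $|P_tu_0|\lesssim\langle x\rangle^D$.

Suppose there is a first point of contact $z=(t,x)$. Evaluate $\varrho$ and $\Lambda$ there, and put $b=\varrho^{\alpha-2}\Lambda\ge\Lambda\ge1$. On $B_\varrho(z)$,
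$$\partial_t\Phi\simeq b,\qquad\varrho^2|\partial_t^2\Phi|+|\partial_t\nabla\Phi|\lesssim b,\qquad|\nabla\Phi|\lesssim\frac{\Lambda}{\langle x\rangle_R},\qquad|\nabla^2\Phi|\lesssim\frac b{R^2}.$$
So $L\Phi\gtrsim b$ there if $R$ is large. Also $|\Phi-\Phi(z)|_{B_r(z)}\le1$ for
$$r=c\min\big(\varrho,\ b^{-1/2},\ \langle x\rangle_R/\Lambda\big),$$
with a small fixed $c\le1$.

Let $K=K_0\langle x\rangle^s$. Using $\alpha D/2\ge s$ and $\kappa D_*=1+\kappa-s$, we get
$$\theta:=\frac{Kr^{\alpha-2}}b\lesssim\frac K\Lambda+\frac K{\Lambda^{\alpha/2}}+\frac{K\Lambda^\kappa}{\langle x\rangle_R^{1+\kappa}}\lesssim A^{-\alpha/2}+A^\kappa\big(R^{D-D_*}+\delta\big)^\kappa.$$
Choosing $A$ large and then $R$ large makes $\theta$ as small as we like, for all small $\delta$.

Since $Kr^\alpha=\theta br^2\le\theta$, Proposition 9 applies with $\varepsilon=CKr^\alpha$. It gives $b\lesssim Kr^{\alpha-2}=\theta b$, a contradiction. Hence $u<\Phi$, and we let $\delta\to0$. For the lower bound, $-U$ solves the equation with nonlinearities $-F_i(-\,\cdot)$. ∎

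## 5. Proof of Theorem 1

### Interior regularity

**Proposition 11.** There is $c>0$ with the following property. Let the size be at most 1 on $B_1$, and let $U$ solve $\mathrm{Eq}(\chi,0)$ there. If $M\ge1$, $\operatorname{osc}_{B_1}u\le M$ and $|\chi|_{B_1}\le M^{-\kappa}$, then $[U]_{B_{c/(2M)}}\le1$.

*Proof.* Put $\varepsilon=M^{-\kappa}$ and $\mathsf d(z)=\frac12-|z|$. Call $\theta\in(0,1]$ *good* if $[U]_{B_{\theta\mathsf d(z)}(z)}\le1$ for all $z\in B_{1/2}$. By (3), all sufficiently small $\theta$ are good, and any number below a good one is good. It suffices to show that if $\theta\le c/M$ is good, then so is $2\theta$.

Fix $z$, and put $\mathsf d=\mathsf d(z)$, $r=\theta\mathsf d$ and $R=AMr$. Here $A\ge4$ and $Ac\le1/8$, so $4r\le R\le\mathsf d/8$.

For $y\in B_{\mathsf d/2}(z)$ we have $[U]_{B_{r/2}(y)}\le1$. So $f=\chi F(U)$ satisfies $\|f\|_{B_{r/2}(y)}\lesssim\varepsilon$, and (3) gives $\|f\|_{B_{4r}(z)}\lesssim\varepsilon$. Moreover
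$$|Lu(\phi_y^\lambda)|\lesssim\varepsilon\min(\lambda,r)^{\alpha-2}\qquad\text{for }y\in B_{4r}(z),\ \lambda\le R.$$
For $\lambda\le r/4$ this is (5). For larger $\lambda$, a partition of unity writes $\phi_y^\lambda$ as a combination of test functions at scale $r/4$, with coefficients of bounded total mass.

Apply (8) to $u$ with $\lambda=R$. Bound the terms with $\lambda_k\le r$ by their suprema and the others by their derivatives:
$$\operatorname{osc}_{B_{4r}(z)}u\lesssim\frac{Mr}R+\varepsilon\sum_{\lambda_k\le r}\lambda_k^\alpha+\varepsilon r^{\alpha-2}\sum_{\lambda_k>r}\lambda_k^2\,\frac r{\lambda_k}\lesssim\frac1A+A\varepsilon Mr^\alpha.$$
Since $\varepsilon Mr^\alpha=(Mr)^\alpha\le c^\alpha$, Lemma 6 gives $[U]_{B_{2r}(z)}\lesssim A^{-1}+Ac^\alpha$. Choose $A$ large and then $c$ small. ∎

**Corollary 12.** Let $U$ be as in Proposition 10, and put
$$\nu=\frac{s+D}\alpha,\qquad q=s+(2-\alpha)\nu=\frac{2s+(1+\kappa)D}{1-\kappa}.$$
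There is $c_1>0$ such that, for all $z=(t,x)\in\Omega$ and $K=K_0\langle x\rangle^s$,
$$[U^{z,r,K}]_{B_1}\le1\qquad\text{for }r\le c_1\varrho(t)\langle x\rangle^{-\nu},\tag{12}$$
$$|u(t,x)-P_tu_0(x)|\lesssim t^{\alpha/2}\langle x\rangle^{q+1}.\tag{13}$$

*Proof.* Apply Proposition 11 to $U^{z,\rho,K}$ with $M=C\langle x\rangle^D$ and $\rho=c'\varrho(t)\langle x\rangle^{-(s+\kappa D)/\alpha}$. For small $c'$ its hypothesis holds by (7). Since $\rho/M\simeq\varrho(t)\langle x\rangle^{-\nu}$, this proves (12).

For (13), let $\Phi=(\delta+A\vartheta(t))\langle x\rangle_R^{q+1}$ with $0<\delta\le1\le A$. For a fixed large $R$ we have $L\Phi\ge\frac12A\varrho^{\alpha-2}\langle x\rangle^{q}$. Since $q\ge D$, the function $v=u-P_tu_0-\Phi$ is negative for large $|x|$ and for small $t$.

At a first zero $z$ of $v$, rescale with $r=c_1\varrho(t)\langle x\rangle^{-\nu}$. By (12) and Lemmas 4 and 5,
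$$\inf_{B_r(z)}L\Phi\lesssim Kr^{\alpha-2}\lesssim\varrho^{\alpha-2}\langle x\rangle^q.$$
This is impossible for large $A$. Let $\delta\to0$, and argue likewise for $-u$. ∎

### Existence

Fix $n$ and an open set $O'$ with $\operatorname{supp}\chi_n\subset O'\Subset\Omega$. Suppose that $H=\lambda\mathcal G(\chi_nF(P_tu_0+H))$ in $\mathcal D^\gamma(O')$ for some $\lambda\in[0,1]$.

The right side extends $H$ to $\Omega$, and $U=P_tu_0+H$ solves $\mathrm{Eq}(\lambda\chi_n,0)$. The function $u-P_tu_0$ is bounded and vanishes for small $t$. So Proposition 10 and (12) bound $H$ in $\mathcal D^\gamma(O')$, uniformly in $\lambda$. By Lemma 7 and Schaefer's fixed point theorem, $\mathrm{Eq}(\chi_n,0)$ has a solution $U_n$ of this form.

The bounds of Proposition 10, (12) and (13) are uniform in $n$. A subsequence of $U_n$ therefore converges locally uniformly to some $U\in\mathcal D^\gamma_{\rm loc}(\Omega)$ obeying the same bounds. In particular $U$ has initial datum $u_0$.

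The first condition in (6) passes to the limit pointwise. On a compact set, for large $n$ and small $\lambda$, (4) gives
$$\big|\big(Lu_n-\Pi_z(F(U_n(z))\Xi)\big)(\phi_z^\lambda)\big|\le C\lambda^{\gamma+\alpha-2},$$
with $C$ independent of $n$. This also passes to the limit, so $Lu=\mathcal R(F(U)\Xi)$. Together with Proposition 10, this proves part 1.

### Uniqueness

Assume now that $F^{(N)}$ is Lipschitz.

**Lemma 13.** There is $\varepsilon_1>0$ with the following property. Let the size be at most 1 on $B_1$. Let $U,\tilde U$ solve $\mathrm{Eq}(\varepsilon,0)$ there, with a constant $0<\varepsilon\le\varepsilon_1$ and $[U]_{B_1},[\tilde U]_{B_1}\le1$. Then $\|U-\tilde U\|_{B_{1/4}}\lesssim\sup_{B_1}|u-\tilde u|$.

*Proof.* Let $\mathcal S=\sup\{\|U-\tilde U\|_{B_r(z)}:|z|+4r\le1\}$, which is finite. For each such ball, (3) gives $\|U-\tilde U\|_{B_{2r}(z)}\lesssim\mathcal S$. Lemmas 4 and 6 on $B_{2r}(z)$ then give $\mathcal S\lesssim\sup|u-\tilde u|+\varepsilon\mathcal S$. Absorb the last term. ∎

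Let $U,\tilde U$ be two solutions in the class of part 1, and put $w=u-\tilde u$. Then $|w|\lesssim\langle x\rangle^D$.

We will find $T_0>0$ with the following property: if $J=(t_1,t_2)\subset(0,T)$, $|J|\le T_0$, and $w(t)\to0$ locally uniformly as $t\downarrow t_1$, then $w=0$ on $J\times\mathbb R^d$. Iterating gives $w=0$, and then $U=\tilde U$ by Lemma 13.

Put $\bar\nu=(2-s)/(2-\alpha)$. Condition (U) says $q\le2$, that is, $\bar\nu\ge\nu$. Condition (E) implies $s<\alpha$, so $\bar\nu\ge1$. Define
$$\varrho_J=\frac14\Big(1+\frac1{t-t_1}+\frac1{t_2-t}\Big)^{-1/2},\qquad\Phi=\frac1{t_2-t}\exp\Big[\Big(1+A\int_{t_1}^t\varrho_J^{\alpha-2}\Big)\langle x\rangle^2\Big].$$
Given $A$, choose $T_0$ so that $A\int_J\varrho_J^{\alpha-2}\le1$ whenever $|J|\le T_0$. Implicit constants below do not depend on $A$ or $J$. For large $A$,
$$L\Phi\ge\big(A\varrho_J^{\alpha-2}-C\big)\langle x\rangle^2\Phi\ge\tfrac12A\varrho_J^{\alpha-2}\langle x\rangle^2\Phi.$$

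The ratio $|w|/\Phi$ tends to zero at spatial infinity and at both ends of $J$. Suppose it has a maximum $\mu>0$, attained at $z=(t,x)$. Exchanging the solutions if necessary, assume $w(z)>0$. Put
$$K=K_0\langle x\rangle^s,\qquad r=A^{-1/2}\varrho_J(t)\langle x\rangle^{-\bar\nu}.$$
For large $A$, (12) applies to both solutions, and $Kr^\alpha\le K_0A^{-\alpha/2}\le\varepsilon_1$. Moreover
$$\operatorname{osc}_{B_r(z)}\log\Phi\lesssim1+r\langle x\rangle+Ar^2\varrho_J^{\alpha-2}\langle x\rangle^2\lesssim1.$$
Hence $|w|\lesssim\mu\Phi(z)$ on $B_r(z)$.

By Lemmas 13 and 4, the rescaled solutions satisfy $\|F(U^{z,r,K})-F(\tilde U^{z,r,K})\|_{B_{1/4}}\lesssim\mu\Phi(z)$. Apply Lemma 5 on $B_{1/4}$ to $(w-\mu\Phi)\circ S_{z,r}$, which is maximal at 0. After dividing by $\mu r^2\Phi(z)$ we obtain
$$A\varrho_J^{\alpha-2}\langle x\rangle^2\lesssim Kr^{\alpha-2}=K_0A^{1-\alpha/2}\varrho_J^{\alpha-2}\langle x\rangle^2.$$
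This is false for large $A$, which proves part 2.

### Stability

The bounds of Proposition 10, (12) and (13) hold uniformly for the solutions $U_n$ in part 3. The limit argument from the existence proof applies with $(\Pi^n,\Gamma^n)$ in place of the fixed model. So every subsequence has a further subsequence converging locally uniformly to a solution for $(\Pi,\Gamma)$ and $u_0$. Part 2 identifies the limit. Theorem 1 is proved. ∎

## 6. The case $\kappa<1/3$

Now $V$ has basis $\mathbf 1,\mathcal I\Xi_j,X_k$, and $\gamma<2\alpha$.

**Lemma 14.** Let $Y_i$ be functions on $\Omega$, let $\xi_i=LY_i$, and let $Y_j\diamond\xi_i$ be distributions. Suppose that for $z=(t,x)$, $|y-z|\le2$, $\lambda\le1$ and $B_\lambda(z)\subset\Omega$,
$$|Y(y)-Y(z)|\lesssim\langle x\rangle^s|y-z|^\alpha,\qquad\big|(Y_j\diamond\xi_i-Y_j(z)\xi_i)(\phi_z^\lambda)\big|\lesssim\langle x\rangle^{2s}\lambda^{2\alpha-2}.\tag{14}$$
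Then these data define a model satisfying (H).

Suppose that on some open set $Y_j\diamond\xi_i=Y_j\xi_i-c_{ij}$, with $\xi_i,c_{ij}$ locally bounded. There, the solutions of $\mathrm{Eq}(1,0)$ correspond exactly to the continuous weak solutions of
$$Lu=\sum_iF_i(u)\xi_i-\sum_{i,j}c_{ij}F_i'(u)F_j(u).\tag{15}$$

*Proof.* Set $\Gamma_{yz}\mathcal I\Xi_j=\mathcal I\Xi_j+(Y_j(y)-Y_j(z))\mathbf 1$, and
$$\Pi_z\Xi_i=\xi_i,\qquad\Pi_z(X\Xi_i)=(\,\cdot-\bar z)\xi_i,\qquad\Pi_z(\mathcal I(\Xi_j)\Xi_i)=Y_j\diamond\xi_i-Y_j(z)\xi_i.$$
The algebraic conditions are immediate. The bounds (2) follow from (14) and $\xi_i=L(Y_i-Y_i(z))$.

Let $U=u\mathbf 1+\sum_jF_j(u)\mathcal I\Xi_j+u'\cdot X$ lie in $\mathcal D^\gamma_{\rm loc}$. In the locally bounded case, $\Pi_z(F(U(z))\Xi)(y)$ differs from the right side of (15) at $y$ by $O(|y-z|^\alpha)$. So that right side equals $\mathcal R(F(U)\Xi)$.

Conversely, if $u$ solves (15), then $Lu$ and $LY$ are locally bounded. So $u$ and $Y$ are locally of parabolic class $C^\gamma$. The choice $u'=\nabla u-\sum_jF_j(u)\nabla Y_j$ gives $U\in\mathcal D^\gamma_{\rm loc}$. ∎

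### Proof of Corollary 2

We use the standard weighted Schauder, paraproduct and commutator estimates recalled in [SZZ2, Appendix A]. The translation below follows [GIP, Section 6]; see also [MP].

Put $Y=\int_0^tP_{t-r}\eta(r)\,dr$. We call $u$ a *paracontrolled solution* if it has initial datum $u_0$ and the following hold on each compact subinterval of $(0,T)$, with some polynomial weight:

* $u$ is parabolically $a$-Hölder for some $a\in(\frac{1+\kappa}2,\alpha]$;
* $u^\sharp=u-F(u)\prec Y$ is bounded in $C^\gamma$ for some $\gamma>1+\kappa$;
* $Lu$ equals the paracontrolled product of [SZZ2, (4.2)].

With $\operatorname{Com}(f,g,h)=(f\prec g)\circ h-f(g\circ h)$, that product is
$$\begin{aligned}&F(u)\prec\eta+F(u)\succ\eta+\big(F(u)-F'(u)\prec u+F'(u)\prec u^\sharp\big)\circ\eta\\&\quad+\operatorname{Com}(F'(u),F(u)\prec Y,\eta)+F'(u)\operatorname{Com}(F(u),Y,\eta)+FF'(u)\Psi.\end{aligned}$$
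Every solution in the sense of [SZZ2, Definition 4.1] is of this kind. We may decrease $\gamma$ so that $\gamma<2a$.

*The model.* Put $Y\diamond\eta=Y\prec\eta+Y\succ\eta+\Psi$. The first bound in (14) is the Schauder estimate.

For the second, work at each time $t'$ with $|t'-t|<\lambda^2$. The terms $Y\succ\eta+\Psi\in C^{2\alpha-2}(\rho_{2s})$ and $(Y(t',x)-Y(t,x))\eta$ obey the bound. What remains is $\sum_j(S_{j-1}Y-Y(t',x))\Delta_j\eta$. For $j\ge1$ the $j$th term has spectrum in an annulus of size $2^j$. Integrating by parts twice when $2^j\lambda>1$, we bound the tested sum by
$$\langle x\rangle^{2s}\sum_j(2^{-j}+\lambda)^\alpha\,2^{j(2-\alpha)}\min\big(1,(2^j\lambda)^{-2}\big)\lesssim\langle x\rangle^{2s}\lambda^{2\alpha-2}.$$

*The ansatz.* We suppress polynomial weights. We use $|\Delta_j(f\prec g)-f\Delta_jg|\lesssim2^{-j(a+\beta)}\|f\|_{C^a}\|g\|_{C^\beta}$ from [GIP, Section 2]. It shows that the condition on $u^\sharp$ is equivalent to
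$$|\Delta_ju-F(u)\Delta_jY|\lesssim2^{-j\gamma}.\tag{16}$$

For a solution from Theorem 1, (12) gives polynomially weighted $\mathcal D^\gamma$ bounds. So $u$ is $\alpha$-Hölder. Integrating its expansion against the kernel of $\Delta_j$, which annihilates affine functions for $j\ge0$, gives (16).

Conversely, let $u$ be a paracontrolled solution. Then $Lu-F(u)\prec\eta$ is bounded in $C^{\gamma-2}$. Together with (16), this shows that $v_j=\Delta_j(u-F(u(z))Y)$ satisfies
$$|v_j(y)|+2^{-2j}|Lv_j(y)|\lesssim2^{-j\alpha}(2^{-j}+|y-z|)^{\gamma-\alpha}.$$
Spectral localization and $\partial_t=L+\Delta$ give (10), with $\gamma$ in place of $\gamma'$. The argument following (10) produces $u'$ such that $U=u\mathbf 1+F(u)\mathcal I\Xi+u'\cdot X\in\mathcal D^\gamma_{\rm loc}$.

*The product.* Keep $u,U,Y$ fixed, and replace $(\eta,\Psi)$ by spatial mollifications $(\eta^k,\Psi^k)$. By Bony's decomposition and the computation in Lemma 14, both the paracontrolled product and $\mathcal R(F(U)\Xi)$ become
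$$F(u)\eta^k+FF'(u)(\Psi^k-Y\circ\eta^k).$$
The paracontrolled product is linear in $(\eta,\Psi)$ and continuous in slightly weaker norms, so it converges as $k\to\infty$. The bound (4) holds uniformly in $k$ and passes to the limit. Hence the two products agree.

The two notions of solution therefore coincide in the class $o(|x|^{D_*})$, and Theorem 1 applies. ∎

By part 3 of Theorem 1 and Lemma 14, the unique solution is also the limit of the solutions of $Lu_n=F(u_n)\eta_n-c_nFF'(u_n)$, for any smooth approximation of $(\eta,\Psi)$ as in [SZZ2, Definition 2.1].

## 7. Proof of Theorem 3

The noises and data depend only on $t$ and $x_1$, and we write $x$ for $x_1$. Put $K=\langle x\rangle^s$, $Y=Y_1+iY_2$ and $\xi=LY$. Then $\sum_jF_j(u)\xi_j=\operatorname{Re}(e^{-iu}\xi)$.

### Non-uniqueness

Assume $q=(2s+(1+\kappa)D)/\alpha>2$. Since $s<\alpha$, we have $D>0$. We build a stationary solution with thin unstable layers at the points $2^k$. A perturbation then travels in from infinity along these layers in finite time.

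**The construction.** Let $\rho_k=2^{-k(s+\kappa D)/\alpha}$ for $k\ge1$. Choose a smooth function
$$\ell(x)\simeq\min_k\big(|x-2^k|+\rho_k\big),\qquad|\ell^{(j)}|\lesssim\ell^{1-j}.$$
One choice is the regularized distance [St, Chapter VI, Theorem 2] from $(x,0)$ to the set $\{(2^k,\rho_k)\}$. For $A\ge2$ define
$$p=\frac A\ell+(K\ell)^{-1/\kappa},\qquad a=-\frac1\ell,\qquad b=-\frac{p'}p,$$
$$\bar u=\int_0^x(p+a),\qquad Y=\int_0^x(a+ib)e^{i\bar u}.$$
With constants independent of $A$,
$$|p^{(j)}|\lesssim p\ell^{-j},\qquad|a^{(j)}|+|b^{(j)}|\lesssim\ell^{-1-j},\qquad\bar u'\simeq p,\qquad p\ell\ge A,\qquad p^{-\kappa}\le K\ell.$$

Where the minimum defining $\ell$ is attained at the index $j$, we have $K\gtrsim2^{js}$. Therefore
$$\int_{|x|\le2^k}p\lesssim Ak^2+\sum_{j\le k+1}2^{-js/\kappa}\rho_j^{-\alpha/\kappa}\lesssim Ak^2+2^{kD}.$$
So $\bar u=O(\langle x\rangle^D)$.

**The model.** Put $\beta=(a+ib)/\bar u'$. Then
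$$|\beta|+\ell|\beta'|\lesssim(p\ell)^{-1}\le(p\ell)^{-\kappa}\le K\ell^\alpha,\qquad Y'=(-i\beta e^{i\bar u})'+i\beta'e^{i\bar u}.$$
Let $I$ be an interval of length $h\le2$. We have $\int_I|\beta'|\lesssim K\int_I\ell^{\alpha-1}\lesssim Kh^\alpha$.

If $\min_I\ell\le h$, then $|\beta|\lesssim Kh^\alpha$ on $I$. Otherwise $\ell$ and $p$ are comparable to constants on $I$, and
$$\operatorname{osc}_I(\beta e^{i\bar u})\lesssim\ell^{-1}\min(h,1/p)\le\ell^{-1}p^{-\kappa}h^\alpha\lesssim Kh^\alpha.$$
This proves the first bound in (14).

Take $c_{ij}=Y_i'Y_j'$. Then
$$Y_j\diamond\xi_i-Y_j(x_0)\xi_i=-\partial_x^2\int_{x_0}^x(Y_j-Y_j(x_0))\,dY_i.$$
Since $\alpha>1/2$, Young's estimate bounds the integral by $CK^2|x-x_0|^{2\alpha}$. This proves the second bound in (14).

**The equation.** For $w=u-\bar u$, equation (15) reads $Lw=\mathcal N(x,w)$, where
$$\begin{aligned}\mathcal N={}&\bar u''-(a'-b\bar u')\cos w-(b'+a\bar u')\sin w\\&-(a\cos w+b\sin w)(b\cos w-a\sin w).\end{aligned}$$
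We compute
$$\mathcal N(x,0)=\mathcal N(x,2\pi)=p'+bp=0,\qquad\partial_w\mathcal N(x,0)=\frac p\ell-b'-b^2,\qquad|\partial_w^2\mathcal N|\lesssim\frac p\ell.$$
So $\bar u$ is a stationary solution. Fix $A$ large. Then there is $w_*\in(0,1]$ such that $\mathcal N\ge pw/(2\ell)$ for $0\le w\le w_*$.

On $I_k=[2^k-\rho_k,2^k+\rho_k]$ we have $p/\ell\gtrsim2^{kD}\rho_k^{-2}=2^{kq}$. Let $\varphi_k=\cos\big(\pi(x-2^k)/(2\rho_k)\big)$ on $I_k$, and zero elsewhere. Since $D>0$, there are $c,k_0$ such that for $k\ge k_0$,
$$\theta(t)\varphi_k\text{ is a subsolution on }I_k\text{ whenever }0\le\theta\le w_*\text{ and }\theta'\le c2^{kq}\theta.\tag{17}$$

**A second solution.** Let $w_n$ solve $Lw_n=\mathcal N(x,w_n)$ on $|x|<2^{n+1}$, with zero boundary values and initial datum $w_*\varphi_n$. By comparison, $0\le w_n\le2\pi$.

Suppose $k_0\le k<n$ and $w_n(t)\ge w_*\varphi_{k+1}$. The Dirichlet heat flow of $w_*\varphi_{k+1}$ on $(0,2^{k+2})$ is a subsolution. By reflection, its kernel at time $\tau$ is at least
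$$G(\tau,x-y)-G(\tau,x+y)-G(\tau,2^{k+3}-x-y),$$
where $G$ is now the one-dimensional heat kernel. Taking $x\in I_k$, $y\in I_{k+1}$ and $\tau=k^{-2}$ gives
$$w_n(t+k^{-2})\ge w_*e^{-Ck^24^k}\varphi_k.$$
Since $q>2$, (17) then gives $w_n(t+2k^{-2})\ge w_*\varphi_k$ if $k_0$ is large. By (17) this lower bound persists at later times.

Enlarge $k_0$ so that $\sum_{k\ge k_0}2k^{-2}<T/2$. Then $w_n(T/2,2^{k_0})\ge w_*$ for all $n>k_0$. By local parabolic estimates, a subsequence converges locally uniformly on $[0,T]\times\mathbb R$ to a bounded solution $w\not\equiv0$ with $w(0)=0$. By Lemma 14, $\bar u$ and $\bar u+w$ both solve (1) with $u_0=\bar u$. ∎

### Non-existence

Let $D>D_*$ and fix $E\in(D_*,D)$. Since $s<\alpha$, we have $E>2>2s/\alpha$. We use a sequence of travelling waves that push the solution upwards.

**The construction.** Put
$$R_n=2^{n^2},\qquad\omega_n=R_n^E,\qquad k_n(x)=(\omega_n/K)^{1/(1+\kappa)},$$
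$$t_n=(\tfrac12-2^{-n})T,\qquad\tau_n=2^{-n-2}T,\qquad\theta_n=\tfrac12\omega_n(t-t_n)+\int_0^xk_n.$$
For some $\epsilon>0$, all large $n$ and all $|x|\le2R_n$,
$$\omega_nk_n^{-2}\le R_n^{-\epsilon},\qquad\Big|\int_0^xk_n\Big|\le\omega_nR_n^{-\epsilon}.\tag{18}$$
The first bound uses $E>2s/\alpha$, and the second uses $E>D_*$.

Choose smooth $0\le\psi_n\le1$ equal to 1 on $\mathcal Q_n=[t_n,t_n+\tau_n]\times[-R_n,R_n]$ and supported in
$$[t_n-\omega_n^{-1},\ t_n+\tau_n+\omega_n^{-1}]\times[-2R_n,2R_n].$$
We require $|\partial_t\psi_n|\lesssim\omega_n$ and uniformly bounded spatial derivatives. For large $n_0$ put
$$Y=\sum_{n\ge n_0}\psi_n\,\omega_nk_n^{-2}e^{i\theta_n},\qquad Y_j\diamond\xi_i=0.$$

**The model.** On the $n$th support,
$$|Y|\le Kk_n^{-\alpha},\qquad|\partial_xY|\lesssim Kk_n^{1-\alpha},\qquad|\partial_tY|+|\partial_x^2Y|\lesssim Kk_n^{2-\alpha}=\omega_n.$$
A ball of radius $1/k_n(x)$ centred in this support meets no other support. Use the derivative bounds below that scale and the bound on $|Y|$ above it. This gives the first bound in (14).

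For the second, let $z$ lie in the $n$th support. Then $|Y(z)||\xi(\phi_z^\lambda)|$ is $O(K^2k_n^{-\alpha}\lambda^{\alpha-2})$ if $\lambda\ge1/k_n$, and $O(K^2k_n^{2-2\alpha})$ otherwise. Both are $O(K^2\lambda^{2\alpha-2})$. Outside the supports, $Y(z)=0$.

**Blow-up.** Let $u$ be a polynomially bounded solution. For $t<T/2$ it solves (15) with $c_{ij}=Y_j\xi_i$. The right side is $O(\omega_n)$ on the $n$th support and zero outside the supports.

On $\mathcal Q_n$, (18) gives $Y=o(1)$ and $\xi=\omega_ne^{i\theta_n}(1+o(1))$. Also $L\theta_n=\omega_n(\frac12+o(1))$. Hence, for large $n$, the function $\theta_n-2\pi j$ is a subsolution on $\mathcal Q_n$ for every integer $j$.

Since $u_0$ is convex, $P_tu_0\ge u_0$. Duhamel's formula gives $u(t_n)\ge-C\omega_{n-1}$. It also gives $u\ge R_n^D-C\omega_n\ge\theta_n$ on the sides $x=\pm R_n$ of $\mathcal Q_n$.

Both $\omega_{n-1}$ and $\omega_nR_n^{-\epsilon}$ are $o(\omega_n\tau_n)$. So there is an integer $0\le j_n=o(\omega_n\tau_n)$ with $\theta_n-2\pi j_n\le u$ on the parabolic boundary of $\mathcal Q_n$. The classical comparison principle, applied to polynomially bounded functions on a slab if $d>1$, gives
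$$u(t_n+\tau_n,0)\ge\big(\tfrac12-o(1)\big)\omega_n\tau_n\longrightarrow\infty.$$
This contradicts the continuity of $u$ at $(T/2,0)$. ∎
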